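\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\SL}{SL}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Expanders in groups with polynomial Dehn function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finitely generated group whose Cayley graph contains isometric copies of a sequence of expanders, and whose word problem is solvable in polynomial time. Using a theorem of Birget, Ol'shanskii, Rips and Sapir, we deduce that some finitely presented group with Dehn function at most $n^{18}$ contains expanders quasi-isometrically. Thus a polynomial isoperimetric inequality does not imply property A, coarse embeddability into Hilbert space, or the Baum--Connes conjecture with coefficients. The main ingredient is a small cancellation labelling of congruence Cayley graphs in which the label of an edge can be computed in time logarithmic in the size of the graph.
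\end{abstract}

\maketitle

\section{Introduction}

Label the oriented edges of a graph $X$ by letters from a finite set $S$. Taking the words read around the closed paths of $X$ as relators, one obtains a group $G(X)$ generated by $S$, and each component of $X$ maps to the Cayley graph of $G(X)$. In general this map may collapse everything. However, if no long word can be read in two different places in $X$, then \emph{graphical small cancellation theory} shows that the map is an isometric embedding.

Gromov \cite{Gro} used random labellings to map expanders into groups; see also Arzhantseva and Delzant \cite{AD}. The following theorem of Osajda gives the sharpest form of the conclusion.

\begin{theorem}\cite{Osa}\label{thm:osajda}
Let $(Y_n)$ be a sequence of finite connected graphs of uniformly bounded degree, with girth tending to infinity and with diameter at most a fixed multiple of the girth. Then there is a finitely generated group whose Cayley graph contains isometric copies of infinitely many of the $Y_n$. \qed
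\end{theorem}

\noindent When the $Y_n$ are expanders, such groups are called \emph{Gromov monsters}. They do not coarsely embed into Hilbert space, so they do not have Yu's property A \cite{Yu}, and they violate the Baum--Connes conjecture with coefficients \cite{HLS,WY}. They can be taken to be recursively presented, and Sapir \cite{Sap} embedded one in the fundamental group of a closed aspherical manifold. Monsters are also the raw material for many later examples, such as those in \cite{AT}, and the labelling technique remains in active use \cite{TD}.

It is natural to ask how complicated a group has to be in order to contain expanders. For a finitely presented group, the basic measure of complexity is the Dehn function. A group with subquadratic Dehn function is hyperbolic \cite{Bow}, whence it has finite asymptotic dimension \cite{Roe} and contains no expanders. Is a \emph{polynomial} Dehn function enough to exclude them? By work of Birget, Ol'shanskii, Rips and Sapir \cite{BORS}, this is equivalent to asking whether expanders are excluded from groups with word problem in NP.

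To the best of our knowledge this question has been open, and the existing constructions do not bear on it. They prove that a good labelling exists, either by the probabilistic method or, as in the work of Esperet and Giocanti \cite{EG}, by counting. The number of vertices of an expander is at least exponential in its girth. Thus merely writing down a labelling found in this way takes time exponential in the length of the shortest relator that it contributes. This contrasts with other exotic limits of hyperbolic groups, such as Tarski monsters, for which Darbinyan \cite{Dar} has found examples with very fast word problem.

We answer the question by giving a labelling that can be evaluated one edge at a time.

\begin{theorem}\label{thm:intro}
There is a finitely generated group $G$ with word problem solvable in deterministic polynomial time, whose Cayley graph contains isometric copies of a sequence of $4$-regular expanders of unbounded girth. The group $G$ embeds without distortion in a finitely presented group with Dehn function at most $n^{18}$.
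\end{theorem}

We do not reach the quadratic case: whether a group with quadratic Dehn function can contain expanders is left open.

The construction runs as follows. Our graphs are Cayley graphs of a free subgroup of $\SL_2(\Z)$ modulo large powers of two. As in \cite{Osa}, the labelling has two parts, one to distinguish places within a single graph, and one to distinguish different graphs.

For the first part, we view a vertex as a rational point on a torus and record a bounded number of its binary digits. Our free group acts on the torus in such a way that along \emph{every} reduced path, small errors double at each step in at least one of the two directions. Hence the recorded digits along a path of length $2B$ determine the next $B$ digits at its midpoint. This is the principle behind the symbolic coding of hyperbolic toral automorphisms, and it is close in spirit to the reconstruction of truncated linear congruential generators \cite{FHKLS}. By itself it recovers the vertex only from paths of length comparable to the girth, which is too long. We therefore record digits at many equally spaced positions, so that a short path recovers all the blocks between them at once.

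For the second part, we use a colouring pulled back from the \emph{previous} graph in a very sparse tower. That graph is so small that a good colouring can be found by exhaustive search at negligible cost.

\subsection*{Outline of the paper}

Section \ref{sec:prelim} records the results that we quote on small cancellation and Dehn functions. Section \ref{sec:graphs} introduces our graphs. The two parts of the labelling are built in Sections \ref{sec:addresses} and \ref{sec:levels}. In Section \ref{sec:main} we define the group, state the main theorem, Theorem \ref{main}, and prove its geometric part; the algorithmic part occupies Section \ref{sec:word}. Section \ref{sec:dehn} passes to a finitely presented group and draws the analytic consequences. Appendix \ref{sec:colouring} proves the colouring lemma used in Section \ref{sec:levels}.

\section{Preliminaries}\label{sec:prelim}

The edges of our graphs are oriented, but a path may traverse an edge in either direction. A path is \emph{reduced} if it never immediately retraces an edge, and $|p|$ denotes the length of a path $p$. A sequence of \emph{expanders} is a sequence of finite connected graphs of uniformly bounded degree, with cardinalities tending to infinity and Cheeger constants bounded away from zero.

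\begin{definition}\label{def:sc}
A \emph{labelling} of a graph $X$ by a finite set $S$ assigns an element of $S$ to each edge. The \emph{label} of a path is the word in $S^{\pm1}$ read along it, with an edge traversed backwards contributing an inverse letter. We write $G(X)$ for the group generated by $S$ with the labels of all closed paths as relators.

A \emph{piece} is a reduced path that has the same label as some different path in $X$. For $\lambda>0$, the labelling satisfies $C'(\lambda)$ if:
\begin{enumerate}[(1)]
\item the label of every reduced path is a reduced word;
\item every piece contained in a simple closed path $c$ has length less than $\lambda|c|$.
\end{enumerate}
\end{definition}

We need two standard facts. They go back to Gromov and Ollivier \cite{Gro,Oll}; for infinite graphs see Gruber \cite{Gru} and Gruber and Sisto \cite{GS}.

\begin{theorem}\label{thm:sc}
Let $X$ be a graph with a $C'(1/6)$ labelling by $S$.
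\begin{enumerate}[(1)]
\item Any label-preserving map from a component of $X$ to the Cayley graph of $G(X)$ with respect to $S$ is an isometric embedding.
\item Let $w$ be a non-empty cyclically reduced word that is trivial in $G(X)$. Then there is a simple closed path $pq^{-1}$ in $X$ such that the label of $p$ is an initial segment of a cyclic permutation of $w$, and $q$ is a concatenation of at most three pieces (possibly none). \qed
\end{enumerate}
\end{theorem}

Part (2) is the graphical form of Greendlinger's lemma. By \cite{Gru}, the word $w$ bounds a van Kampen diagram whose faces are labelled by simple closed paths and whose interior arcs are pieces. The usual curvature count \cite[Section V.4]{LS} then gives a face bounded by one exterior arc and at most three interior arcs.

Recall that the \emph{Dehn function} of a finite presentation assigns to $n$ the least $N$ such that every trivial word of length at most $n$ is a product of at most $N$ conjugates of relators and their inverses. Running times always refer to multi-tape Turing machines.

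\begin{theorem}\cite[Theorem 1.1]{BORS}\label{thm:bors}
Let $G$ be a finitely generated group whose word problem is solvable by a non-deterministic Turing machine in time at most $T(n)$, where $T^4$ is superadditive. Then $G$ embeds quasi-isometrically as a subgroup of a finitely presented group whose Dehn function is at most $n^2T(n^2)^4$, up to the usual equivalence. \qed
\end{theorem}

\section{Congruence graphs}\label{sec:graphs}

Throughout the rest of the paper, matrices act on row vectors from the right, and $\|\cdot\|$ is the maximum norm on $\R^2$. Set
$$
a=\begin{pmatrix}80&1\\-1&0\end{pmatrix},\qquad h=\begin{pmatrix}1&1\\1&2\end{pmatrix},\qquad b=h^{-1}ah.
$$
Write $A=\{a^{\pm1},b^{\pm1}\}$, and let $\Gamma$ be the subgroup of $\SL_2(\Z)$ generated by $A$. Define four cones in $\R^2\setminus\{0\}$ by
$$
C_a=\{(x,y)\mid |y|\le |x|/4\},\qquad C_{a^{-1}}=\{(x,y)\mid |x|\le |y|/4\},
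$$
$C_b=C_ah$ and $C_{b^{-1}}=C_{a^{-1}}h$. The last two consist of the vectors with slopes in $[2/3,6/5]$ and in $[9/5,7/3]$ respectively. Hence the four cones are pairwise disjoint, and none of them contains $\xi_0:=(1,-1)$.

\begin{lemma}\label{lem:pingpong}
Let $s\in A$ and $\xi\in\R^2\setminus\{0\}$. Then $\|\xi s\|\le 2^{10}\|\xi\|$. If moreover $\xi\notin C_{s^{-1}}$, then $\xi s\in C_s$ and $\|\xi s\|\ge 2\|\xi\|$.
\end{lemma}

\begin{proof}
We have $(x,y)a=(80x-y,x)$ and $(x,y)a^{-1}=(y,80y-x)$, so $a^{\pm1}$ increase norms by a factor of at most $81$. If $\xi=(x,y)\notin C_{a^{-1}}$, then $\|\xi\|\le4|x|$ and $|80x-y|\ge76|x|$. Thus $\xi a\in C_a$ and $\|\xi a\|\ge19\|\xi\|$. The case of $a^{-1}$ is symmetric. As $h^{\pm1}$ increase norms by a factor of at most $3$, the same statements hold for $b^{\pm1}$ with the constants $729$ and $19/9$.
\end{proof}

\begin{corollary}\label{cor:words}
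Let $\gamma=s_1\cdots s_m$ be a reduced word in $A$, with $m\ge1$.
\begin{enumerate}[(1)]
\item If $\xi\notin C_{s_1^{-1}}$, then $\|\xi\gamma\|\ge2^m\|\xi\|$.
\item The vector $\xi_0\gamma$ lies in $C_{s_m}$. In particular, $\Gamma$ is free on $a$ and $b$.
\item The entries of the matrix $\gamma$ have absolute value at most $2^{10m}$.
\end{enumerate}
\end{corollary}

\begin{proof}
As the word is reduced, $C_{s_i}$ is disjoint from $C_{s_{i+1}^{-1}}$ for each $i$. All three statements now follow by applying Lemma \ref{lem:pingpong} repeatedly.
\end{proof}

\begin{definition}\label{def:XB}
For a positive integer $B$, let $N=2^{256B}$. We write $X(B)$ for the graph with vertex set $\SL_2(\Z/N\Z)$ and an edge from $v$ to $vs$ for each vertex $v$ and each $s\in\{a,b\}$.

A path $v_0,\dots,v_m$ in $X(B)$ satisfies $v_i=v_{i-1}s_i$ with $s_i\in A$. We call $s_1\cdots s_m$ its \emph{direction word}. A path is reduced if and only if its direction word is reduced.
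\end{definition}

We store a vertex as four binary strings of length $256B$. Moving along an edge involves only addition and multiplication by fixed integers, so takes time $O(B)$.

\begin{lemma}\label{lem:girth}
The graph $X(B)$ has girth greater than $24B$. The components of the identity in the graphs $X(B)$, $B\ge1$, form a sequence of expanders.
\end{lemma}

\begin{proof}
The girth estimate is Margulis's argument \cite{Mar}. The direction word of a non-trivial reduced closed path of length $m$ is an integer matrix different from $1$ and congruent to $1$ modulo $N$. Corollary \ref{cor:words} gives $2^{10m}+1\ge2^{256B}$, whence $10m+1\ge256B$ and $m>24B$.

The component of the identity is the Cayley graph of the image of $\Gamma$ modulo $N$. Being non-abelian and free, $\Gamma$ is Zariski dense in $\SL_2$. By the theorem of Bourgain and Varj\'u \cite{BV}, the Cayley graphs of the reductions of a finitely generated Zariski dense subgroup of $\SL_d(\Z)$ modulo all positive integers, with respect to a fixed finite generating set, have Cheeger constants bounded away from zero.
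\end{proof}

We will also need to find short paths between given vertices.

\begin{lemma}\label{lem:short}
There is an algorithm, running in time polynomial in $B$, that decides whether two given vertices of $X(B)$ are joined by a path of length less than $6B$, and finds such a path if they are.
\end{lemma}

\begin{proof}
Call the vertices $v$ and $v'$. We seek a reduced word $\gamma$ of length less than $6B$ that is congruent to $v^{-1}v'$ modulo $N$. The entries of such a word have absolute value at most $2^{60B}<N/2$. Hence the only candidate for the matrix $\gamma$ is the lift of $v^{-1}v'$ with entries in $[-N/2,N/2)$.

If this matrix is a non-trivial element of $\Gamma$, then its last letter is the unique $s\in A$ with $\xi_0\gamma\in C_s$. Replace $\gamma$ by $\gamma s^{-1}$ and repeat. The required word exists if and only if this process reaches the identity matrix in fewer than $6B$ steps. All the integers that occur have $O(B)$ digits.
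\end{proof}

\section{Addresses}\label{sec:addresses}

Throughout this section, $B$ is a positive integer, $N=2^{256B}$, and $\delta=2^{-12}$.

\begin{definition}\label{def:address}
Let $v$ be a vertex of $X(B)$ and $j\in\{0,\dots,255\}$. The matrix $2^{jB}v/N$ is well-defined modulo integer matrices. Take its representative with entries in $[0,1)$, round each entry down to a multiple of $\delta$, and call the result $\alpha_j(v)$. The \emph{address} of $v$ is
$$
\alpha(v)=(\alpha_0(v),\dots,\alpha_{255}(v)).
$$
\end{definition}

In other words, we cut each entry of $v$ into $256$ blocks of $B$ binary digits, and record twelve digits from the start of each block. Addresses lie in a finite set $\mathcal{A}$ that does not depend on $B$, and $\alpha(v)$ is computable in time $O(B)$.

The next proposition is the heart of the construction.

\begin{proposition}\label{prop:decode}
A reduced path $v_0,\dots,v_{2B}$ in $X(B)$ is determined by its direction word and the addresses $\alpha(v_0),\dots,\alpha(v_{2B})$. Moreover, it can be computed from these data in time polynomial in $B$.
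\end{proposition}

\begin{proof}
Write $s_1\cdots s_{2B}$ for the direction word. It suffices to compute the midpoint $v_B$. In the first three steps we fix $j\in\{0,\dots,255\}$ and one of the two rows of our matrices.

\emph{Step 1}: We find a linear recursion for the rounding errors. Let $x_i\in[0,1)^2$ represent the chosen row of $2^{jB}v_i/N$, and let $y_i$ be the same row of $\alpha_j(v_i)$. Thus $y_i$ is known, and $\epsilon_i:=x_i-y_i$ lies in $[0,\delta]^2$. As $x_i\equiv x_{i-1}s_i$ modulo $\Z^2$, we have
$$
\epsilon_i-\epsilon_{i-1}s_i\equiv y_{i-1}s_i-y_i \pmod{\Z^2}.
$$
By Lemma \ref{lem:pingpong}, the left hand side has norm at most $(2^{10}+1)\delta<1/2$. It is therefore equal to the representative $c_i$ of the right hand side in $[-1/2,1/2)^2$, which we can compute. Hence $(\epsilon_i)$ is a solution of the system
\begin{equation}\label{eq:system}
\eta_i=\eta_{i-1}s_i+c_i\quad(1\le i\le2B),\qquad \eta_i\in[0,\delta]^2\quad(0\le i\le2B).
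\end{equation}

\emph{Step 2}: We claim that any solution $(\eta_i)$ of \eqref{eq:system} satisfies
\begin{equation}\label{eq:close}
\|\eta_B-\epsilon_B\|\le\delta2^{-B}.
\end{equation}
Indeed, the differences $\zeta_i=\eta_i-\epsilon_i$ have norm at most $\delta$, and
$$
\zeta_{2B}=\zeta_B\,s_{B+1}\cdots s_{2B},\qquad \zeta_0=\zeta_B\,s_B^{-1}\cdots s_1^{-1}.
$$
The direction word is reduced, so the cones $C_{s_{B+1}^{-1}}$ and $C_{s_B}$ are disjoint, and $\zeta_B$ lies outside at least one of them. Part (1) of Corollary \ref{cor:words} then shows that one of $\zeta_{2B}$, $\zeta_0$ has norm at least $2^B\|\zeta_B\|$. This proves the claim.

\emph{Step 3}: We compute a solution. The recursion expresses each $\eta_i$ as an affine function of $\eta_0$, with rational coefficients having $O(B)$ digits. The solutions thus form a non-empty compact convex subset of the plane cut out by $O(B)$ linear inequalities. An extreme point of this set is the intersection of two of the boundary lines, so one can be found in polynomial time by trying all pairs. By \eqref{eq:close}, the resulting vector $y_B+\eta_B$ is within $\delta2^{-B}$ of $x_B$.

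\emph{Step 4}: We put the blocks together. Let $t\in\R/\Z$ be an entry of $v_B/N$. Carrying out the previous steps for all $j$ and both rows, we know each of
$$
t,\ 2^Bt,\ \dots,\ 2^{255B}t
$$
to within $\delta2^{-B}$ in $\R/\Z$. We also know that $2^{256B}t=0$. Suppose that $2^{(j+1)B}t$ is known exactly. This leaves $2^B$ possibilities for $2^{jB}t$, spaced $2^{-B}$ apart. As $\delta<1/2$, the correct one is the one nearest to our approximation, and it is found by a single rounding. Downward induction on $j$ now recovers $t$, and so $v_B$.
\end{proof}

\begin{remark}\label{rem:lambda}
The number $256$ enters only through the ratio between the length $2B$ in Proposition \ref{prop:decode} and the girth. Using more blocks makes this ratio as small as we like, at the cost of a larger alphabet.
\end{remark}

\section{Separating the levels}\label{sec:levels}

Proposition \ref{prop:decode} says nothing about paths that lie in two different graphs. To deal with these, we pass to a sparse tower and add a second colouring.

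\begin{definition}\label{def:tower}
Set $B_0=2$ and $B_{n+1}=2^{2^{2^{B_n}}}$. Write $X_n=X(B_n)$ and $k_n=2B_n$. For $n\ge1$ and a vertex $v$ of $X_n$, we denote by $\bar v$ its reduction to a vertex of $X_{n-1}$.
\end{definition}

Reduction takes paths to paths with the same direction word. Note also that for $n\ge1$ we have
\begin{equation}\label{eq:sizes}
\operatorname{girth}(X_n)>12k_n\qquad\text{and}\qquad |X_{n-1}|\le2^{1024B_{n-1}}\le2^{k_n}.
\end{equation}

\begin{proposition}\label{prop:levels}
There are maps $\beta_n:X_{n-1}\to\{1,\dots,16\}$, $n\ge1$, with the following properties.
\begin{enumerate}[(1)]
\item Let $1\le m<n$. If $(v_i)$ and $(v_i')$ are reduced paths of length $k_m$, in $X_n$ and $X_m$ respectively, with the same direction word, then $\beta_n(\bar v_i)\ne\beta_m(\bar v_i')$ for some $i$.
\item The complete table of values of $\beta_n$ can be computed in time $O(B_n)$.
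\end{enumerate}
\end{proposition}

\begin{proof}
Assume that $\beta_m$ has been defined for $1\le m<n$. For each such $m$, consider a reduced path $P$ of length $k_m$ in $X_{n-1}$. Its vertices are distinct, because $k_m\le k_{n-1}$ is less than the girth of $X_{n-1}$. Declare a colouring of $P$ to be \emph{forbidden} if it agrees with the sequence of values of $\beta_m$ along some path in $X_{m-1}$ with the same direction word.

Such a path in $X_{m-1}$ is determined by its first vertex. Hence by \eqref{eq:sizes}, $P$ has at most $2^{k_m}$ forbidden colourings. Lemma \ref{lem:colouring} gives a colouring of $X_{n-1}$ by sixteen colours in which no path receives a forbidden colouring. Order the vertices by their binary representations, and let $\beta_n$ be the lexicographically first such colouring. Property (1) holds by construction.

For (2), we find $\beta_1,\dots,\beta_n$ in turn by exhaustive search. At each stage there are at most $16^{|X_{n-1}|}$ colourings to try, and testing one takes time polynomial in $2^{B_{n-1}}$. The total time is therefore at most $2^{2^{cB_{n-1}}}$ for an absolute constant $c$. As $cB_{n-1}\le 2^{B_{n-1}}$ for all large $n$, this is $O(B_n)$.
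\end{proof}

\section{The main theorem}\label{sec:main}

We can now define the labelling and the group.

\begin{definition}\label{def:group}
Let $\mathcal{C}=\mathcal{A}\times\{1,\dots,16\}$ and $S=\{a,b\}\times\mathcal{C}\times\mathcal{C}$. For $n\ge1$, the \emph{colour} of a vertex $v$ of $X_n$ is
$$
\kappa(v)=(\alpha(v),\beta_n(\bar v))\in\mathcal{C}.
$$
Label the edge from $v$ to $vs$ by $(s,\kappa(v),\kappa(vs))\in S$. We write $X$ for the labelled graph $\bigsqcup_{n\ge1}X_n$, and $G$ for the group $G(X)$.
\end{definition}

The label of a path of positive length determines its direction word and the colours of all its vertices. The label of an edge of $X_n$ is computable in time $O(B_n)$, which is $O(\log|X_n|)$.

\begin{theorem}\label{main}
The labelling of $X$ satisfies $C'(1/12)$, and the finitely generated group $G$ has the following properties.
\begin{enumerate}[(1)]
\item The Cayley graph of $G$ with respect to $S$ contains isometric copies of a sequence of $4$-regular expanders with girth tending to infinity.
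\item The word problem of $G$ is solvable in deterministic polynomial time.
\item The word problem of $G$ is solvable in non-deterministic quadratic time.
\end{enumerate}
\end{theorem}

We prove the small cancellation condition and part (1) here, and parts (2) and (3) in the next section. Both sections use the following bound.

\begin{lemma}\label{lem:pieces}
Every piece contained in $X_n$ has length less than $k_n$.
\end{lemma}

\begin{proof}
Suppose that $p$ is a reduced path in $X_n$ with $|p|\ge k_n$, and that $p'$ is a path in some $X_m$ with the same label. Then $p$ and $p'$ have the same reduced direction word and the same colours.

If $m\ne n$, their initial segments of length $k_{\min\{m,n\}}$ contradict part (1) of Proposition \ref{prop:levels}. Hence $m=n$. Proposition \ref{prop:decode} now shows that their initial segments of length $k_n=2B_n$ coincide. Having the same first vertex and the same direction word, $p$ and $p'$ are equal. Thus $p$ is not a piece.
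\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, small cancellation and part (1)]
The label of a reduced path is a reduced word, since its direction word is reduced. By Lemma \ref{lem:pieces} and \eqref{eq:sizes}, a piece contained in a simple closed path $c$ of $X_n$ has length less than $k_n<|c|/12$. This gives $C'(1/12)$. Part (1) follows from Lemma \ref{lem:girth} and part (1) of Theorem \ref{thm:sc}, applied to the components of the identity in the graphs $X_n$.
\end{proof}

\section{The word problem}\label{sec:word}

Throughout this section, words are in the alphabet $S^{\pm1}$. We will run a version of Dehn's algorithm. The point is that each step can be found without looking through the graph $X_n$.

\begin{definition}\label{def:shortcut}
A \emph{shortcut} for a cyclically reduced word $w$ is a pair of paths $p,q$ in some $X_n$ such that:
\begin{enumerate}[(1)]
\item $p$ and $q$ have the same initial vertex and the same terminal vertex;
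\item $|p|>9k_n$ and $|q|<3k_n$;
\item the label of $p$ is an initial segment of a cyclic permutation of $w$.
\end{enumerate}
To \emph{apply} the shortcut is to replace this initial segment by the label of $q$, and then cyclically reduce.
\end{definition}

Applying a shortcut does not change the conjugacy class that the word represents in $G$. It decreases the length of the word by at least $\frac23|p|$.

\begin{lemma}\label{lem:shortcut}
Every non-empty cyclically reduced word that is trivial in $G$ has a shortcut.
\end{lemma}

\begin{proof}
Take $p$ and $q$ as in part (2) of Theorem \ref{thm:sc}, say in $X_n$. Lemma \ref{lem:pieces} gives $|q|<3k_n$, and \eqref{eq:sizes} gives $|p|+|q|>12k_n$.
\end{proof}

It follows that a cyclically reduced word is trivial in $G$ if and only if applying shortcuts, in any order and for as long as possible, ends with the empty word. If the word has length $\ell$, there are at most $\ell$ rounds. Only the graphs $X_n$ with $B_n\le\ell$ are involved, and we can list these $B_n$ and tabulate the corresponding $\beta_n$ in time $O(\ell)$.

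\begin{proof}[Proof of Theorem \ref{main}, part (2)]
It suffices to find a shortcut for a cyclically reduced word $w$, or to certify that there is none, in time polynomial in $|w|$. We run through all $n$ with $9k_n<|w|$, and all initial segments $u$ of cyclic permutations of $w$ with $|u|>9k_n$. There are polynomially many such choices.

For each, we first decide whether $u$ is the label of a path $p$ in $X_n$. Apply the algorithm of Proposition \ref{prop:decode} to the directions and addresses listed in the first $k_n$ letters of $u$. If $p$ exists, then this algorithm finds its initial vertex. We may therefore discard $u$ if the algorithm fails, or if its output is not in $\SL_2(\Z/2^{256B_n}\Z)$. Otherwise we follow the direction word of $u$ from the proposed initial vertex, compute the label of the resulting path, and compare it with $u$.

If $p$ exists, then it is unique by Lemma \ref{lem:pieces}. Lemma \ref{lem:short} decides whether its endpoints are joined by a path $q$ of length less than $6B_n=3k_n$, and finds one if so. We then compute the label of $q$. Each of these operations takes polynomial time.
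\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part (3)]
Let the input have length $\ell$, and begin by cyclically reducing it. In each round, the machine guesses a cyclic permutation of the current word, an initial segment $u$ of it, an index $n$ with $9k_n<|u|$, a vertex of $X_n$, and the direction word of a path $q$ of length less than $3k_n$. It checks that these data describe a shortcut whose path $p$ has label $u$, and if so applies it. The machine accepts on reaching the empty word.

Rotating and reducing the word take time $O(\ell)$ per round. Checking the determinant of the guessed vertex takes time $O(B_n^2)$. Following an edge and computing its label take time $O(B_n)$, and there are $|p|+|q|$ edges to follow. As $B_n\le|p|$, a round takes time $O(\ell+|p|^2)$.

Each round shortens the word by at least $\frac23|p|$, so the lengths $|p|$ over all rounds sum to at most $\frac32\ell$. The total time is thus $O(\ell^2)$.
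\end{proof}

\section{Polynomial Dehn functions}\label{sec:dehn}

The following corollary completes the proof of Theorem \ref{thm:intro}.

\begin{corollary}\label{cor:dehn}
The group $G$ is an undistorted subgroup of a finitely presented group $H$ with Dehn function at most $n^{18}$. In particular, a sequence of expanders with girth tending to infinity embeds in $H$ with uniform quasi-isometry constants.
\end{corollary}

\begin{proof}
By part (3) of Theorem \ref{main}, we may apply Theorem \ref{thm:bors} with $T(n)=Cn^2$ for a suitable constant $C$. The function $T^4$ is superadditive, and $n^2T(n^2)^4=C^4n^{18}$. The second statement follows from part (1) of Theorem \ref{main}.
\end{proof}

\begin{corollary}\label{cor:analytic}
There is a finitely presented group $H$ with polynomial Dehn function such that:
\begin{enumerate}[(1)]
\item $H$ does not coarsely embed into $L^p$ for any $p\in[1,\infty)$;
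\item $H$ does not have property A, its asymptotic dimension is infinite, and its reduced $C^*$-algebra is not exact;
\item $H$ does not satisfy the Baum--Connes conjecture with coefficients.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $H$ as in Corollary \ref{cor:dehn}. Translating the copies of the expanders far apart gives a coarse embedding of their coarse disjoint union into $H$. Expanders do not coarsely embed into $L^p$ by the Poincar\'e inequalities of \cite{Mat}, which proves (1).

Property A implies coarse embeddability into Hilbert space \cite{Yu}. It is implied by finite asymptotic dimension \cite{HR}, and by exactness of the reduced $C^*$-algebra \cite{Oza}. Hence (2) follows from (1).

Finally, the Baum--Connes assembly map with suitable coefficients is not surjective for any countable group into which a sequence of expanders with girth tending to infinity coarsely embeds \cite{HLS,WY}. This gives (3).
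\end{proof}

\begin{remark}
We have not tried to optimise the exponent $18$, most of which comes from Theorem \ref{thm:bors}; compare the more efficient simulations in \cite{CW}. By the results recalled in the introduction, the exponent cannot be less than $2$. We do not know whether $2$ is attained.
\end{remark}

\appendix

\section{A colouring lemma}\label{sec:colouring}

Statements of the following kind are usually deduced from the Lov\'asz local lemma, as in \cite{Osa}. We give a short proof by the counting method of Rosenfeld \cite{Ros}, which was first applied to small cancellation labellings in \cite{EG}.

\begin{lemma}\label{lem:colouring}
Let $Z$ be a finite graph in which every vertex has degree at most four. Suppose that for each $k\ge1$ and each path $P$ of length $k$ in $Z$ with distinct vertices, at most $2^k$ of the maps from the vertices of $P$ to $\{1,\dots,16\}$ are declared forbidden. Then there is a map from the vertices of $Z$ to $\{1,\dots,16\}$ whose restriction to no such path is forbidden.
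\end{lemma}

\begin{proof}
Call a colouring of a set $U$ of vertices \emph{admissible} if its restriction to no path contained in $U$ is forbidden. Let $M(U)$ be the number of admissible colourings of $U$, so that $M(\varnothing)=1$. It suffices to show that
\begin{equation}\label{eq:count}
M(U)\ge12\,M(U\setminus\{v\})\qquad\text{whenever } v\in U.
\end{equation}
We do this by induction on $|U|$.

There are $16M(U\setminus\{v\})$ colourings of $U$ that are admissible on $U\setminus\{v\}$. If one of these is not admissible on $U$, then it is forbidden on some path $P$ in $U$ that passes through $v$. Fix such a path, of length $k$ say, and one of its forbidden colourings. The number of our colourings that extend it is at most $M(U\setminus P)$. The path $P$ has $k$ vertices other than $v$, so the inductive hypothesis gives
$$
M(U\setminus P)\le12^{-k}M(U\setminus\{v\}).
$$
At most $(k+1)\cdot4\cdot3^{k-1}$ paths of length $k$ with distinct vertices pass through $v$. Hence
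$$
M(U)\ge\Big(16-\sum_{k\ge1}(k+1)\cdot4\cdot3^{k-1}\cdot2^k\cdot12^{-k}\Big)M(U\setminus\{v\}).
$$
The sum equals $\frac43\sum_{k\ge1}(k+1)2^{-k}=4$, which gives \eqref{eq:count}.
\end{proof}

\end{document}
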